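\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mss}{\mu_{\rm ss}}
\newcommand{\cl}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}

\title[Stationary states of gradient exclusion processes]{Sharp
hydrostatics and stationary fluctuations of boundary driven gradient
exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the boundary driven gradient exclusion processes of Farfan, Landim
and Mourragui, we show that hydrostatics and Fick's law hold at rate
$1/N$, which is optimal for the density. When the speed change is
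weak, we prove a Poincar\'e inequality for the stationary state and a
central limit theorem for its density field. These results hold in
every dimension $d\ge2$, arbitrarily far from equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

The stationary state of a lattice gas placed between reservoirs of
different densities is rarely explicit. For models with a nonlinear
hydrodynamic equation, the law of large numbers under this state goes
back to \cite{ELS, KLO} in dimension one. Farfan, Landim and Mourragui
\cite[Theorem 2.1]{FLM} proved it in any dimension, without a rate,
for the exclusion process with exchange rates
\[
r_{x,x+e_i}(\eta)\;=\;1+a\,(\eta_{x-e_i}+\eta_{x+2e_i})\,,\qquad a>-1/2\,.
\]

We strengthen their theorem in two ways. The first concerns the size
of the error. For all $a>-1/2$, all $d\ge2$ and all smooth boundary
densities, the empirical measure is within $O(1/N)$ of the stationary
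profile. This order cannot be improved. In dimension two it is the
size of the fluctuations, and in higher dimensions it is the size of a
bias created at the reservoirs.

The second concerns the fluctuations. Spohn \cite{Sp} predicted that
they are Gaussian, with long range correlations. For boundary driven
systems, the proofs we know of use a linear equation for the mean
density or a product stationary state, see \cite{Sp, LMO, DC, GNR}.
Otherwise the main tool is the relative entropy estimate of Jara and
Menezes \cite{JM}, which yields fluctuations in dimension $d\le3$. It
was applied in \cite{GJMM} to the stationary state of a
reaction-diffusion model close to equilibrium. Recently Landim and
Sethuraman \cite{LS} obtained the nonequilibrium fluctuations of
gradient exclusion processes on the torus, over bounded time
intervals, for $d\le 3$. They leave the case $d\ge4$ open. The
obstacle is that in high dimension the distance to local equilibrium
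exceeds the size of the fluctuations.

We prove Spohn's prediction in every dimension $d\ge2$, with no
restriction on the difference between the reservoir densities,
provided $|a|\le a_0$. The constant $a_0>0$ does not depend on $N$, so
the hydrodynamic equation remains nonlinear. For large $|a|$ we obtain
the optimal rate, but not the central limit theorem.

The proof does not require an approximation of the stationary state at
the scale of the fluctuations. We mark one site and let the mark
travel with the exchanges. The conditional density at the mark, given
all other sites, satisfies an $L^p$ energy estimate, from which it
follows that it is close to the stationary profile with overwhelming
probability. On this event the derivative of the semigroup at the mark
satisfies an $L^2$ energy estimate. The latter gives both a
Poincar\'e inequality and the Boltzmann--Gibbs principle of Brox and
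Rost \cite{BR}.

Several ingredients are borrowed. Section \ref{s3} combines the
replacement argument of \cite{GPV}, the expansion of the entropy
production in centered variables of \cite{JM}, and the $H^{-1}$ norm
used in \cite{CY, GOVW}. Deriving a Poincar\'e inequality from a
gradient bound is the idea of Bakry and \'Emery \cite{BE}. Functional
inequalities for the stationary states of weakly anharmonic chains
were obtained in \cite{Me, Lu}. We also use canonical paths and the
site by site interpolation familiar from the Efron--Stein inequality.

\section{Notation and Results}

Fix $d\ge2$. Let $\Omega=(-1,1)\times\bb T^{d-1}$, with boundary
$\Gamma=\Gamma_-\cup\Gamma_+$, where $\Gamma_\pm=\{u_1=\pm1\}$. Let
$\Omega_N=\{-N+1,\dots,N-1\}\times\bb T_N^{d-1}$,
$\Gamma_N^\pm=\{x_1=\pm(N-1)\}$ and
$\Gamma_N=\Gamma_N^-\cup\Gamma_N^+$. Fix $a>-1/2$ and a $C^\infty$
function $b:\Gamma\to(0,1)$. (In \cite{FLM}, $b$ is only $C^2$.)

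A configuration is an element $\eta$ of $X_N=\{0,1\}^{\Omega_N}$. We
set $\eta_x=b(x/N)$ when $|x_1|=N$, so that $r_{x,x+e_i}$ is defined
for every bond of $\Omega_N$. For $x\in\Gamma_N^\pm$ let
$b_x=b((x\pm e_1)/N)$ and $x'=x\mp e_1$. The generator of \cite{FLM}
is
\begin{align*}
\cl f(\eta)\;=\;&\sum_{i=1}^d\ \sum_{x,\,x+e_i\in\Omega_N}
r_{x,x+e_i}(\eta)\,[f(\eta^{x,x+e_i})-f(\eta)]\\
&+\sum_{x\in\Gamma_N}\{\eta_x(1-b_x)+(1-\eta_x)b_x\}\,[f(\eta^x)-f(\eta)]\,,
\end{align*}
where $\eta^{x,y}$ is $\eta$ with the values at $x$, $y$ exchanged and
$\eta^x$ is $\eta$ flipped at $x$. The process has semigroup
$P_t=e^{tN^2\cl}$ and a unique stationary state $\mss$. We write
$\Upsilon(f)=\cl f^2-2f\cl f$, and $\partial_xf$ for the value of $f$
with $\eta_x=1$ minus its value with $\eta_x=0$.

Let $\varphi(s)=s(1+as)$, $\chi(s)=s(1-s)$ and $\sigma=2\chi\varphi'$.
The stationary profile $\bar\rho$ solves $\Delta\varphi(\bar\rho)=0$
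in $\Omega$, with $\bar\rho=b$ on $\Gamma$. It is smooth on
$\overline\Omega$. Fix $t_0>0$ such that $2t_0\le b\le1-2t_0$. By the
maximum principle $\bar\rho$ obeys the same bounds. Set
\[
\rho_x=\bar\rho(x/N)\,,\qquad \omega_x=\eta_x-\rho_x\,,
\]
and let $\nu$ be the product measure on $X_N$ with densities $\rho_x$.

Throughout, $N$ is large. The positive constants $c$, $C$ do not
depend on $N$, and they can be chosen uniformly in $|a|\le1/4$.

\subsection{Hydrostatics}

Let $\pi^N=N^{-d}\sum_x\eta_x\delta_{x/N}$ be the empirical measure
and $W_{x,x+e_i}=r_{x,x+e_i}(\eta_x-\eta_{x+e_i})$ the current.

\begin{theorem}\label{t1}
Let $a>-1/2$. For every $G\in C_c^\infty(\Omega)$,
\[
E^{\mss}\Big[\,\Big|\langle\pi^N,G\rangle-\int_\Omega G\bar\rho\,du\Big|\,\Big]
\;\le\;\frac{C(G)}N\,.
\]
Moreover, uniformly in $-N+1\le j\le N-2$,
\[
E^{\mss}\Big[\frac{2N}{N^{d-1}}\sum_{x:\,x_1=j}W_{x,x+e_1}\Big]
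\;=\;\int_{\Gamma_-}\varphi(b)-\int_{\Gamma_+}\varphi(b)+O(1/N)\,.
\]
\end{theorem}

For $d=2$ the first bound is optimal by Theorem \ref{t4} below. For
$d\ge3$ it is optimal by the next result.

\begin{proposition}\label{p1}
Let $d\ge3$ and let $b$ take distinct constant values $b_\pm$ on
$\Gamma_\pm$. There exists $H\in C_c^\infty(\Omega)$ such that, for all
sufficiently small $a\ne0$,
\[
\liminf_{N\to\infty}\,N\,\Big|E^{\mss}\langle\pi^N,H\rangle
-\int_\Omega H\bar\rho\,du\Big|\;>\;0\,.
\]
\end{proposition}

\subsection{Stationary fluctuations}

The first result states that local equilibrium survives conditioning
on all sites but one. Let $\kappa=1/[720(d+1)]$.

\begin{theorem}\label{t2}
For every $K$ there is $a_0=a_0(K,d,b)>0$ such that, for $|a|\le a_0$,
\[
\mss\Big\{\max_{x\in\Omega_N}\big|\mss(\eta_x=1\,|\,\eta_y,\ y\ne x)
-\rho_x\big|>N^{-\kappa}\Big\}\;\le\;CN^{-K}.
\]
\end{theorem}

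\begin{theorem}[Poincar\'e inequality]\label{t3}
For every $K$ there is $a_0=a_0(K,d,b)>0$ such that, for $|a|\le a_0$
and all $f:X_N\to\bb R$,
\[
\Var_{\mss}(f)\;\le\;C\sum_{x\in\Omega_N}E^{\mss}\big[(\partial_xf)^2\big]
+CN^{-K}\|f\|_\infty^2\,.
\]
\end{theorem}

Let $\mc A=\varphi'(\bar\rho)\Delta$, with Dirichlet boundary
conditions. This operator is self-adjoint in
$L^2(\Omega,du/\varphi'(\bar\rho))$. Let $\{U_n\}$ be an orthonormal
basis of eigenfunctions, $\mc AU_n=-\alpha_nU_n$, with
$0<\alpha_1\le\alpha_2\le\cdots$. Define the fluctuation field by
\[
Y^N(G)\;=\;N^{-d/2}\sum_{x\in\Omega_N}G(x/N)\,\{\eta_x-E^{\mss}[\eta_x]\}\,.
\]

\begin{theorem}\label{t4}
There is $a_0=a_0(d,b)>0$ such that, for $|a|\le a_0$ and every
$G\in C(\overline\Omega)$, the law of $Y^N(G)$ under $\mss$ converges
to the centered Gaussian law with variance
\[
\mc C(G)\;=\;\int_0^\infty dt\int_\Omega\sigma(\bar\rho)\,
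\|\nabla e^{t\mc A}G\|^2\,du\,.
\]
The variance of $Y^N(G)$ converges to $\mc C(G)$.
\end{theorem}

By linearity the finite dimensional distributions converge as well.
Differentiating $\int\chi(\bar\rho)(e^{t\mc A}G)^2du$ in time gives
\begin{equation}\label{cov}
\mc C(G)=\int_\Omega\chi(\bar\rho)G^2\,du+\frac12\int_0^\infty dt
\int_\Omega\Delta[\sigma(\bar\rho)]\,(e^{t\mc A}G)^2\,du\,.
\end{equation}
The second term describes the long range correlations.

\begin{remark}
By Proposition \ref{p1}, one cannot in general center $Y^N$ at
$\bar\rho$. In Theorems \ref{t2}--\ref{t4}, the smallness of $a$ is
needed in Step 3 of Lemma \ref{l41} and in Lemma \ref{l52}. We expect
that it can be removed, but we do not prove this.
\end{remark}

\section{Hydrostatics and Fick's law}\label{s3}

In this section $a>-1/2$ is arbitrary. Theorem \ref{t1} rests on two
estimates, stated in Lemma \ref{l32}. One bounds the Dirichlet form by
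the mean square deviation of the density in boxes of side $\ell$, and
the other goes in the opposite direction. They close for
$\ell=N^{1/2}$.

Functions $G$ on $\Omega_N$ are extended by $0$ to $\{|x_1|=N\}$. Let
$\Delta_iG_x=G_{x+e_i}+G_{x-e_i}-2G_x$, $\Delta_N=\sum_i\Delta_i$ and
$(F,G)=\sum_xF_xG_x$. The gradient condition reads
$W_{x,x+e_i}=h^i_x-h^i_{x+e_i}$, where
\[
h^i_x=\eta_x+a\,(\eta_{x-e_i}\eta_x+\eta_x\eta_{x+e_i}-\eta_{x-e_i}\eta_{x+e_i})\,.
\]
For $x\in\Gamma_N$,
\begin{equation}\label{beta}
h^1_x+b_x-\eta_x=\varphi(b_x)+a\beta_x\,,\qquad
\beta_x:=(\eta_x-b_x)(\eta_{x'}+b_x)\,.
\end{equation}
Summing by parts, and using that $\varphi(\bar\rho)$ is smooth and
harmonic, we get
\begin{equation}\label{lin}
\cl(\omega,G)=\sum_{i,x}\Delta_iG_x\{h^i_x-\varphi(\rho_x)\}
+a\sum_{x\in\Gamma_N}G_x\beta_x+O(N^{-4})\sum_x|G_x|\,,
\end{equation}
where the last term does not depend on $\eta$. With
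$F^i_x=\omega_{x-e_i}\omega_x+\omega_x\omega_{x+e_i}-\omega_{x-e_i}\omega_{x+e_i}$,
\begin{equation}\label{hexp}
h^i_x-\varphi(\rho_x)=\varphi'(\rho_x)\omega_x+aF^i_x
+\frac aN\,\partial_{u_i}\bar\rho(x/N)\,(\omega_{x+e_i}-\omega_{x-e_i})+O(N^{-2})\,.
\end{equation}

Fix an integer $1\le\ell\le N^{1/2}$. Let $\mathsf p$ be the fourfold
convolution of the uniform law on $\{-\ell,\dots,\ell\}$. Extend a
function on $\Omega_N$ by odd reflection across $x_1=\pm N$, and let
$\mc K$ be the convolution with $\mathsf p^{\otimes d}$. Since
$\mathsf p$ is symmetric and unimodal, the kernel of $\mc K$ on
$\Omega_N$ satisfies $0\le\mc K(x,y)\le C\ell^{-d}$. It has range
$4\ell$ in the sup norm. Its row sums are at most $1$, and equal $1$
at distance more than $4\ell$ from $\Gamma_N$.

By Fourier analysis, $\mc K$ commutes with each $\Delta_i$, and as
operators $0\le\mc K\le1$ and $1-\mc K\le C\ell^2(-\Delta_N)$. The
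multiplier of $\mathsf p$ at frequency $\xi\in[-\pi,\pi]$ is at most
$C(1+\ell|\xi|)^{-4}$, and that of $\Delta_i\Delta_N^{-1}$ lies in
$[0,1]$. Hence the kernels of $\mc K$ and of
$\Delta_i\Delta_N^{-1}\mc K$ have discrete gradients
$O(\ell^{-d-1})$. Let $\hat\omega=\mc K\omega$, so that
$|\hat\omega_x|\le1$.

A \emph{move} $\tau$ is an exchange over a bond or a flip at a site of
$\Gamma_N$, and $\nabla_\tau f=f\circ\tau-f$. For a probability
density $g$ with respect to $\nu$, let
\[
D_\tau=\int(\nabla_\tau\sqrt g)^2d\nu\,,\qquad
\delta=N^{-d}\sum_\tau D_\tau\,,\qquad
q=N^{-d}\sum_x\int\hat\omega_x^2\,g\,d\nu\,.
\]
Write $\omega_A=\prod_{z\in A}\omega_z$.

\begin{lemma}\label{l31}
Fix a finite set $A\subset\bb Z^d$. Let $\Psi_x:X_N\to\bb R$ satisfy
$\sum_x\Psi_x^2\le N^d$ and $|\nabla_\tau\Psi_x|\le\ell^{-d-1}$ for all
$\eta$, $\tau$. Then
\begin{equation}\label{rep}
N^{-d}\sum_{x:\,x+A\subset\Omega_N}
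\Big|\int\Psi_x\,\{\omega_{x+A}-\hat\omega_x^{|A|}\}\,g\,d\nu\Big|
\le C(\ell\sqrt\delta+\ell^{-d})\,.
\end{equation}
For arbitrary functions with $|\Psi_x|\le1$,
\begin{equation}\label{repb}
N^{1-d}\sum_{x\in\Gamma_N}\Big|\int\Psi_x\,\omega_x\,g\,d\nu\Big|
\le C\big(\sqrt{N\delta}+\max_x\|\partial_x\Psi_x\|_\infty\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{repb} follows from Schwarz inequality and the
identity $\int\omega_zH\,d\nu=\chi(\rho_z)\int\partial_zH\,d\nu$.

For \eqref{rep}, replace the factors one at a time. We must bound
$\int(\omega_z-\hat\omega_x)\,\omega_B\,\Phi\,d\nu$, where
$B\cup\{z\}\subset x+A$, $z\notin B$ and $\Phi=\Psi_x\hat\omega_x^jg$.
Let $n_x^2=1+\int\Psi_x^2g\,d\nu$, so that $\sum_xn_x^2\le CN^d$. By
Schwarz inequality,
\[
V_\tau:=\int|\nabla_\tau\Phi|\,d\nu\le Cn_x\big(\sqrt{D_\tau}+\ell^{-d-1}\big)\,.
\]
Write
\[
\omega_z-\hat\omega_x=\sum_y\mc K(x,y)(\omega_z-\omega_y)
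+\Big(1-\sum_y\mc K(x,y)\Big)\omega_z\,.
\]
The sites $y\in B$ contribute at most $Cn_x\ell^{-d}$. For $y\ne z$,
let $H_{10}$, $H_{01}$ be the values of a function $H$ at
$(\eta_z,\eta_y)=(1,0)$, $(0,1)$. Then
\[
\int(\partial_zH-\partial_yH)\,d\nu
=\int\{H_{10}-H_{01}+(\rho_y-\rho_z)\partial_y\partial_zH\}\,d\nu\,.
\]
Taking $H=\omega_B\Phi$ we obtain, for $y\notin B$ and $|y-z|\le C\ell$,
\[
\Big|\int(\omega_z-\omega_y)\,\omega_B\Phi\,d\nu\Big|
\le C\int|\Phi(\eta^{z,y})-\Phi(\eta)|\,d\nu
+\frac{C\ell}N\int|\partial_z\Phi|\,d\nu\,.
\]
Also $|\int\omega_z\omega_B\Phi\,d\nu|\le\int|\partial_z\Phi|\,d\nu$.

Decompose $\eta\mapsto\eta^{z,y}$ into exchanges, back and forth along
the path which adjusts one coordinate after the other. Decompose
$\eta\mapsto\eta^z$ likewise, along the segment from $z$ to the
nearest site of $\Gamma_N$, with one flip there. An exchange alters
$\nu$ by a factor $1+O(1/N)$, so all partial products alter it by a
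bounded factor. Therefore
\[
\Big|\int(\omega_z-\hat\omega_x)\,\omega_B\Phi\,d\nu\Big|
\le Cn_x\ell^{-d}+C\sum_\tau w(x,\tau)V_\tau\,.
\]
Here $w(x,\cdot)$ gives weight $\mc K(x,y)$ to the moves of the path
from $z$ to $y$, and weight
$\ell/N+\mathbf 1\{\mathrm{dist}(x,\Gamma_N)\le4\ell\}$ to those of
the segment. The row and column sums of $w$ are at most $C\ell$.
Summing over $x$ and applying Schwarz inequality gives \eqref{rep}.
\end{proof}

Let $V=\cl^*1$, the adjoint being taken in $L^2(\nu)$. As the rates
are bounded below,
\begin{equation}\label{dir}
2\int\sqrt g\,\cl\sqrt g\,d\nu=\int Vg\,d\nu-\int\Upsilon(\sqrt g)\,d\nu
\le\int Vg\,d\nu-cN^d\delta\,.
\end{equation}
Let $Q=N^{-d-2}(\omega,(-\Delta_N)^{-1}\mc K\omega)$, and note that
$0\le Q\le C$.

\begin{lemma}\label{l32}
We have $|V|\le CN^{d-2}$. For every density $g$, with
$\mf e=\ell\sqrt\delta+\ell^{-d}+N^{-2}$,
\begin{align}
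N^{2-d}\int Vg\,d\nu&\le C\big\{q+\mf e+(|a|+N^{-1})\sqrt{N\delta}\big\}\,,\label{Vest}\\
N^2\int\cl Q\;g\,d\nu&\le-cq+C\big\{\mf e+|a|(N^{-1}+\sqrt{N\delta})\big\}\,.\label{Qest}
\end{align}
\end{lemma}

\begin{proof}
Expand $V=\sum_Ac_A\omega_A$. Since $\int V\,d\nu=0$, we have
$c_\varnothing=0$. Next,
$\chi(\rho_x)c_{\{x\}}=\int\cl\eta_x\,d\nu$ and
\[
\int h^i_x\,d\nu-\varphi(\rho_x)=-a(\rho_{x+e_i}-\rho_x)(\rho_{x-e_i}-\rho_x)\,.
\]
So by \eqref{lin}, $c_{\{x\}}$ is $O(N^{-4})$ off $\Gamma_N$ and
$O(|a|N^{-1}+N^{-2})$ on $\Gamma_N$.

The flips contribute to $V$ an affine function of $\eta$. With
$l_x=\log[\rho_x/(1-\rho_x)]$, the bond $\{x,y\}$, $y=x+e_i$,
contributes
\[
r_{x,y}\big(e^{(\eta_x-\eta_y)(l_y-l_x)}-1\big)
=(h^i_x-h^i_y)(l_y-l_x)+O(N^{-2})\,,
\]
a function of four consecutive sites. Sum by parts. For $|A|\ge2$, we
find that $c_A$ vanishes unless $A$ has diameter at most $3$, and that
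$c_A=O(N^{-2})$, with one exception: if $A=\{x,x'\}$, $x\in\Gamma_N$,
then $c_A=O(|a|N^{-1}+N^{-2})$. The bound on $|V|$ follows, and Lemma
\ref{l31} gives \eqref{Vest}.

For \eqref{Qest}, let $G=(-\Delta_N)^{-1}\hat\omega$. Then $N^2\cl Q$
is $2N^{-d}$ times the right hand side of \eqref{lin}, plus a
quadratic variation term. A move changes $\omega$ by $0$ or
$\pm\mathsf v_\tau$, where $\mathsf v_\tau$ is
$\mathbf 1_x-\mathbf 1_y$ or $\mathbf 1_x$. Since
$\sum_\tau\mathsf v_\tau\otimes\mathsf v_\tau=-\Delta_N$, the
quadratic variation term is at most
$CN^{-d}\operatorname{tr}\mc K\le C\ell^{-d}$.

For $x\in\Gamma_N$, the maximum principle gives $|G_x|\le N$, and
$|\partial_xG_x|\le(-\Delta_N)^{-1}(x,x)\le1$. As
$\beta_x=\omega_x(\eta_{x'}+b_x)+O(1/N)$, the boundary term is bounded
by \eqref{repb}.

In the bulk term insert \eqref{hexp}, and use \eqref{rep} with
$\Psi_x$ a constant multiple of $\Delta_iG_x$. This replaces
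$\omega_x$ by $\hat\omega_x$ and $F^i_x$ by $\hat\omega_x^2$, also for
$x\in\Gamma_N$, where $F^1_x=\omega_x\omega_{x'}$. Since
$\Delta_NG=-\hat\omega$, what remains is
\[
-2N^{-d}\sum_x\int\hat\omega_x^2\,\{1+a(2\rho_x+\hat\omega_x)\}\,g\,d\nu\,.
\]
Now $\rho_x+\hat\omega_x$ is within $C\ell/N$ of $[0,1]$. Hence
$2\rho_x+\hat\omega_x\in[0,2]$, and the expression in braces is at
least $\min\{1,1+2a\}>0$.
\end{proof}

Take $g=d\mss/d\nu$. Since
$0=\int g\,\cl\log g\,d\nu\le2\int\sqrt g\,\cl\sqrt g\,d\nu$,
inequality \eqref{dir} gives $cN^d\delta\le\int Vg\,d\nu$. For
$\ell=\lfloor N^{1/2}\rfloor$, Lemma \ref{l32} then shows that both
$q$ and $N^2\delta$ are at most $C(\sqrt{N\delta}+N^{-1})$. Hence
\begin{equation}\label{dq}
\delta\le CN^{-3},\qquad q\le CN^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $Z(G)=N^{-d}\sum_xG(x/N)\omega_x$. If $G$ is smooth and vanishes on
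$\Gamma$, then by \eqref{lin}, \eqref{hexp} and a summation by parts,
\begin{equation}\label{LZ}
\begin{split}
N^2\cl Z(G)=Z(\mc AG)&+aN^{-d}\sum_{i,x}\partial^2_{u_i}G(x/N)F^i_x\\
&+aN^{1-d}\sum_{x\in\Gamma_N}NG(x/N)\,\beta_x+O(\|G\|_{C^4}N^{-2})\,.
\end{split}
\end{equation}
Let $Z=Z(U_n)$ and $\psi(z)=(z^2+N^{-2})^{1/2}$. Then $|\psi'|\le1$,
$0\le\psi''\le N$ and $z\psi'(z)\ge|z|-N^{-1}$. A move changes $Z$ by
at most $\|U_n\|_{C^1}N^{-d-1}$. By stationarity,
\[
0=N^2E^{\mss}[\cl\psi(Z)]\le E^{\mss}[\psi'(Z)N^2\cl Z]+C\|U_n\|_{C^1}^2N^{1-d}.
\]
Insert \eqref{LZ}. As $N^{-d}\le\ell^{-d-1}$, Lemma \ref{l31} applies
to a multiple of $\psi'(Z)$. Together with \eqref{dq} it gives
\[
E^{\mss}|Z(U_n)|\le C(1+\|U_n\|_{C^4})^2N^{-1},
\]
with $C$ independent of $n$. By elliptic regularity and Weyl's law,
$\|U_n\|_{C^4}$ grows polynomially in $n$, while the coefficients of
$G\in C_c^\infty(\Omega)$ in the basis $\{U_n\}$ decay faster than any
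power. Summing over $n$ proves the first assertion.

The mean total current $\mc J$ through a section does not depend on
the section, and it equals
$\mp\sum_{x\in\Gamma_N^\pm}E^{\mss}[b_x-\eta_x]$. Add these two
expressions to the $2N-2$ given by the gradient condition. By
\eqref{beta},
\[
2N\mc J=\Big(\sum_{x\in\Gamma_N^-}-\sum_{x\in\Gamma_N^+}\Big)
\big\{\varphi(b_x)+aE^{\mss}[\beta_x]\big\}\,.
\]
The second assertion follows from \eqref{repb} and \eqref{dq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Take $\ell=\lfloor N^{2/5}\rfloor$. Since $d\ge3$ and
$\delta\le CN^{-3}$, we have $\mf e=o(1/N)$. Lemma \ref{l32} now gives
$\limsup_NNq\le C|a|$, and then $\limsup_NN^3\delta\le C|a|$.

Let $H=H(u_1)\ge0$ be smooth, even, compactly supported and nonzero.
Let $G=G(u_1)$ solve $-\mc AG=H$, $G(\pm1)=0$, and take expectations in
\eqref{LZ}. By \eqref{rep} the term with $F^i_x$ is at most
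$(Ca^2+o(1))/N$ in absolute value. Write
\[
\beta_x=2b_x(\rho_x-b_x)+\omega_x(\eta_{x'}+b_x)+(\rho_x-b_x)\omega_{x'}+O(N^{-2})\,.
\]
The second term is controlled by \eqref{repb}. The proof of
\eqref{repb}, with one exchange added, shows that the average of
$|E^{\mss}[\omega_{x'}]|$ over $\Gamma_N$ tends to $0$. Therefore
\[
\limsup_{N\to\infty}\Big|N\,E^{\mss}[Z(H)]
-2a\sum_\pm b_\pm G'(\pm1)\bar\rho\,'(\pm1)\Big|\le C|a|^{3/2}.
\]
As $a\to0$, the sum converges to $-\frac14(b_+-b_-)^2\int H\ne0$.
Finally, the Riemann sums of $H\bar\rho$ have error $o(1/N)$.
\end{proof}

The next sections need a rough bound which holds with very high
probability. List the sites $z_1,z_2,\dots$ of $\Omega_N$ by
nondecreasing first coordinate. Take independent samples of $\mss$ and
$\nu$. For $0\le j\le|\Omega_N|$, let $\mf h_j$ be the law of the
configuration which equals the first sample on $\{z_1,\dots,z_j\}$ and
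the second one elsewhere. The measures $\mf h_jP_t$, $t\ge0$, are
called \emph{admissible}. They are strictly positive, and $\mss$ is
one of them.

\begin{lemma}\label{l33}
Uniformly over admissible measures $\mu$,
\[
\mu\Big\{\Big|\sum_{x\in\Lambda}\omega_x\Big|>CN^{d-1/36}
\text{ for some rectangle }\Lambda\subset\Omega_N\Big\}\le Ce^{-c\sqrt N}.
\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor N^{1/2}\rfloor$ and
$\|\omega\|_*^2=N^{-d-2}(\omega,(-\Delta_N)^{-1}\omega)$. The operator
bounds on $\mc K$ and $-\Delta_N\ge cN^{-2}$ give
\begin{equation}\label{Qn}
Q\le\|\omega\|_*^2\le Q+\frac CN\,,\qquad
Q\le CN^{-d}\sum_x\hat\omega_x^2+\frac CN\,.
\end{equation}
By \eqref{Qest}, there is $c_0>0$ such that $\mc W=N^2\cl Q+c_0Q$
satisfies $\int\mc Wg\,d\nu\le C(\sqrt{N\delta}+N^{-1})$ for all
densities $g$. Fix $s\le1$. By the Feynman--Kac bound
\cite[Appendix 1, Section 7]{KL}, whose proof does not use the
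invariance of the reference measure, and by \eqref{dir},
\begin{align*}
&\log\bb E_\nu\exp\Big\{N^{d+1/2}\int_0^se^{c_0t}\,\mc W(\eta(t))\,dt\Big\}\\
&\qquad\le\sup_{\delta\ge0}\{CN^{d+1}\sqrt\delta+CN^d-cN^{d+2}\delta\}\le CN^d .
\end{align*}
Since $\nu(\eta)\ge e^{-CN^d}$, from any initial configuration the
time integral exceeds $CN^{-1/2}$ with probability at most $e^{-N^d}$.

With $G$ as in Lemma \ref{l32},
$\sum_\tau(\mathsf v_\tau,G)^2=(G,-\Delta_NG)\le CN^{d+2}$. Hence
$\sum_\tau(\nabla_\tau Q)^2\le CN^{-d-2}$. The martingale part of
$e^{c_0t}Q(\eta(t))$ thus has jumps $O(N^{-2})$ and predictable
variation $O(N^{-d})$ on $[0,1]$. By Bernstein's inequality,
\[
Q(\eta(s))\le e^{-c_0s}Q(\eta(0))+CN^{-1/2}
\]
outside an event of probability $Ce^{-cN}$. Iterate over at most $N+1$
time intervals ending at $t$. Outside an event of probability
$Ce^{-cN}$,
\begin{equation}\label{prop}
\|\omega(t)\|_*^2\le\|\omega(0)\|_*^2\,\mathbf 1\{t<N\}+CN^{-1/2}.
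\end{equation}
So $\|\omega\|_*\le CN^{-1/4}$ with the required probability under
$\mss$. The same holds under $\nu$, by \eqref{Qn} and Hoeffding's
inequality.

The norm $\|\omega\|_*$ is the supremum of $N^{-d}(\omega,\phi)$ over
$N^{2-d}(\phi,-\Delta_N\phi)\le1$, and such $\phi$ satisfy
$(\phi,\phi)\le CN^d$. Let $\Lambda$ be a rectangle or a set
$\{z_1,\dots,z_j\}$, and let $1/N\le\varepsilon\le1$. Approximate
$\mathbf 1_\Lambda$ by a cutoff which vanishes at $|x_1|=N$, has
increments $O(1/\varepsilon N)$ and differs from $\mathbf 1_\Lambda$ at
$O(\varepsilon N^d)$ sites. This gives
\[
\|\omega\mathbf 1_\Lambda\|_*+N^{-d}\Big|\sum_{x\in\Lambda}\omega_x\Big|
\le C\big(\varepsilon^{-1}\|\omega\|_*+\varepsilon^{1/2}\big)\,.
\]
The choice $\varepsilon=N^{-1/6}$ shows that
$\|\omega\|_*\le CN^{-1/12}$ with the required probability under
$\mf h_j$, hence under $\mf h_jP_t$ by \eqref{prop}. The choice
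$\varepsilon=N^{-1/18}$ concludes the proof.
\end{proof}

\section{The conditional densities}\label{s4}

This section proves Theorem \ref{t2}, for all admissible measures. We
introduce a convex functional of the conditional densities. Lemma
\ref{l41} shows that it dissipates, up to an error caused by the
variation of $\bar\rho$. Lemma \ref{l43} absorbs this error with the
help of Lemma \ref{l33}.

A \emph{marked configuration} $\zeta$ carries the symbol $*$ at one
site $x$, the mark, and a value $0$ or $1$ at every other site. Let
$\zeta^i\in X_N$ be obtained by replacing $*$ by $i$. Given a strictly
positive probability measure $\mu$, define functions of $\zeta$ by
\[
\mu^i=\mu(\zeta^i),\quad S=\mu^0+\mu^1,\quad\theta=\frac{\mu^1}S,\quad
\lambda=\log\frac{\mu^1}{\mu^0},\quad m=\theta-\rho_x\,.
\]
Write $\theta_x(\eta)$, $m_x(\eta)$ for their values at $\eta$ marked
at $x$. Thus $\theta_x$ is the conditional probability of $\eta_x=1$
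given the other sites. Let $M_n=N^{-d}\sum_\zeta S|m|^n\le2$.

An \emph{edge} $e=\{\zeta,\zeta'\}$ is a pair of distinct marked
configurations related by the exchange of the symbols on a bond, or by
a flip at an unmarked site of $\Gamma_N$. Primes denote values at
$\zeta'$, $\nabla_e$ is the difference along $e$, and
\[
\gamma_e=\min\{1,|\lambda-\lambda'|\}\;\ge\;|\theta-\theta'|\,.
\]
The edge is \emph{moving} if the bond contains the mark. It is
\emph{adjacent} if the bond is $\{y,y+e_i\}$ and the mark is $y-e_i$ or
$y+2e_i$.

Let $\tilde\cl$ be the generator on pairs $(\zeta,i)$ under which
$\zeta^i$ evolves by $\cl$ and the mark follows the exchanges,
including those of equal values. An exchange permutes the possible
marks. Hence, if $\mu_t=\mu P_t$,
\begin{equation}\label{lift}
\frac d{dt}\sum_{\zeta,i}\mu_t^i(\zeta)\Psi(\zeta,i)
=N^2\sum_{\zeta,i}\mu^i_t(\zeta)\,\tilde\cl\Psi(\zeta,i)
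\end{equation}
for every $\Psi$. We shall use four observations.

\begin{itemize}
\item[(O1)] On an adjacent edge, the rate for $i=1$ exceeds the rate
for $i=0$ by $a$. On all other edges the rates do not depend on $i$.

\item[(O2)] On a moving edge one of $\mu^0$, $\mu^1$ is unchanged.
Hence $|\mu^i-\mu'^i|\le C\gamma_e(S+S')$, and $S'/S=e^{O(\gamma_e)}$
if $\gamma_e<1$.

\item[(O3)] Reading three sites from the mark, an adjacent edge is
$\mathsf e_0=\{(*,p,\bar p),(*,\bar p,p)\}$, where $\bar p=1-p$.
Associate with it the moving edges
\[
\mathsf e_1=\{(*,p,\bar p),(p,*,\bar p)\},\qquad
\mathsf e_2=\{(p,*,\bar p),(p,\bar p,*)\}.
\]
For $*=p$, the edges $\mathsf e_0$ and $\mathsf e_2$ give the same
pair of configurations. For $*=\bar p$, the two ends of $\mathsf e_2$
coincide.

\item[(O4)] Sliding the mark in the first coordinate direction
partitions the marked configurations into paths of $2N-2$ moving edges,
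ending at $\Gamma_N$. Thus, for any function $\Theta$,
\[
\sum_\zeta\Theta^2\le CN^2\sum_{e\text{ moving}}(\nabla_e\Theta)^2
+CN\sum_{\zeta\text{ marked in }\Gamma_N}\Theta^2 .
\]
\end{itemize}

Fix an even integer $k\ge2$. In this section constants may depend on
$k$. For $\rho\in[2t_0,1-2t_0]$ let
\[
w_\rho(s)=\frac{\min\{|s-\rho|,t_0\}^k}{\chi(s)^{k+2}}\,,\qquad
\Phi_\rho(\theta)=\int_\rho^\theta(\theta-s)\,w_\rho(s)\,ds\,.
\]
The function $\Phi_\rho$ is convex and comparable to
$(\theta-\rho)^{k+2}\chi(\theta)^{-k}$. Set
\begin{gather*}
\mc B(\mu)=N^{-d}\sum_\zeta S\,\Phi_{\rho_x}(\theta)\,,\qquad
\mc S=S\chi(\theta)^{-k},\qquad
\mf d_e=\sum_{\zeta\in e}\mc S\,(|m|+\gamma_e)^k\gamma_e^2\,,\\
\mc D(\mu)=N^{2-d}\Big\{\sum_e\mf d_e
+\sum_{\zeta\text{ marked in }\Gamma_N}\mc S\,m^{k+2}\Big\}\,.
\end{gather*}
Note that $\mc S\ge S$, and that $\mc S\le CS$ if $|m|\le t_0$. For a
moving edge let $\mf r_e=\sum_{\zeta\in e}S\,(N^{-2}m^k+N^{-k})$, so that
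\[
N^{2-d}\sum_{e\text{ moving}}\mf r_e\le C(M_k+N^{2-k})\,.
\]
By Young's inequality, for $\zeta$ in a moving edge $e$ and any
$\varepsilon>0$,
\begin{equation}\label{young}
\begin{aligned}
\mc S\,(|m|+\gamma_e+N^{-1})^k\gamma_e^2&\le C(\mf d_e+\mf r_e)\,,\\
S\,(|m|+\gamma_e+N^{-1})^k(\gamma_eN^{-1}+N^{-2})&\le\varepsilon\mf d_e+C_\varepsilon\mf r_e\,.
\end{aligned}
\end{equation}

\begin{lemma}\label{l41}
There is $a_0(k,d,b)>0$ such that, for $|a|\le a_0$ and $\mu_t=\mu P_t$,
\[
\frac d{dt}\mc B(\mu_t)\le-c\,\mc D(\mu_t)+CM_k(\mu_t)+CN^{2-k}.
\]
\end{lemma}

\begin{proof}
The derivative of $S\Phi_\rho(\theta)$ with respect to $\mu^i$ is
$\Psi^i_\rho(\theta)=\int_\rho^\theta(i-s)w_\rho(s)\,ds$. By
\eqref{lift}, $N^{d-2}\,d\mc B/dt$ equals $\sum\mu^i\tilde\cl\Psi$,
with $\Psi(\zeta,i)=\Psi^i_{\rho_x}(\theta)$. An exchange edge with
rates $r^0$, $r^1$ contributes
\[
-\sum_ir^i\,(\mu^i-\mu'^i)\,\{\Psi(\zeta,i)-\Psi(\zeta',i)\}\,.
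\]

\smallskip\noindent\emph{Step 1: the dissipation.}
Let $\rho$ be the value of the profile at the mark of one end of $e$,
and set
\[
D_e=\sum_i(\mu^i-\mu'^i)\{\Psi^i_\rho(\theta)-\Psi^i_\rho(\theta')\}
=\int_{\theta'}^\theta\{S(\theta-s)+S'(s-\theta')\}\,w_\rho(s)\,ds\,.
\]
Assume $\lambda'\le\lambda$. Substitute $s=e^\xi/(1+e^\xi)$, and let
$\varpi(\xi)=\min\{|s-\rho|,t_0\}^k\chi(s)^{-k}/s$. Then
\begin{equation}\label{De}
D_e=\int_{\lambda'}^\lambda\big\{\mu^1(1-e^{\xi-\lambda})
+\mu'^1(e^{\xi-\lambda'}-1)\big\}\,\varpi(\xi)\,d\xi
\end{equation}
and $\Psi^1_\rho(\theta)-\Psi^1_\rho(\theta')=\int_{\lambda'}^\lambda\varpi$.

Let $\xi_\rho$ correspond to $s=\rho$. The function $\varpi$ is
comparable to $\min\{|\xi-\xi_\rho|,1\}^k$ times a function with
Lipschitz logarithm. Hence, if $I$ is an interval of length at most
$1$ and $I'$ is one of its halves,
\begin{equation}\label{doub}
\int_{I'}\varpi\ge c\,|I|\max_I\varpi\,.
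\end{equation}
If moreover $\lambda\in I$, then $\mu^1\max_I\varpi$ is comparable to
$\mc S(|\theta-\rho|+|I|)^k$, and likewise for $\lambda'$. Use
$I=[\lambda-\gamma_e,\lambda]$ for the first term in \eqref{De}, and
$I=[\lambda',\lambda'+\gamma_e]$ for the second. We get
\[
D_e\ge c\sum_{\zeta\in e}\mc S\,(|\theta-\rho|+\gamma_e)^k\gamma_e^2\,.
\]
Thus $D_e\ge c\,\mf d_e$ if $e$ is not moving, and
$D_e\ge c\,\mf d_e-C\mf r_e$ if it is.

By (O1), an exchange edge which is neither moving nor adjacent
contributes $-r^0D_e$. A flip edge contributes $-D_e$, with $\mu^i$
and $\mu'^i$ multiplied by the respective flip rates. This does not
change $\theta$ or $\theta'$, so the contribution is at most
$-c\,\mf d_e$.

\smallskip\noindent\emph{Step 2: moving edges.}
The contribution differs from $-r^0D_e$ because $\rho_x$ varies by
$O(1/N)$ along $e$. Since $\partial_\rho w_\rho(s)=0$ for
$|s-\rho|>t_0$, we have
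$|\partial_\rho\Psi^i_\rho(\theta)|\le C|\theta-\rho|^k$. By (O2) and
\eqref{young}, for any $\varepsilon>0$ the difference is at most
\[
CN^{-1}\gamma_e\sum_{\zeta\in e}S\,(|m|+\gamma_e+N^{-1})^k
\le\varepsilon\mf d_e+C_\varepsilon\mf r_e\,.
\]

\smallskip\noindent\emph{Step 3: adjacent edges.}
The contribution is at most $-r^0D_e+|a|T_e$, where
$T_e=|\mu^1-\mu'^1|\int_{\lambda'}^\lambda\varpi$. If $\gamma_e=1$,
then \eqref{De} and \eqref{doub} give $T_e\le CD_e$.

Suppose $\gamma_e<1$. Let $\zeta_0=(*,p,\bar p)$ be the end of
$e=\mathsf e_0$ with the larger $\mu^1$. Let $\zeta_1=(p,*,\bar p)$ and
$\gamma_j=\gamma_{\mathsf e_j}$. By (O3),
$|\nabla_{\mathsf e_0}\log\mu^p|=|\nabla_{\mathsf e_2}\lambda|$. Hence
$|\mu^1-\mu'^1|\le\mu^1(\zeta_0)(\gamma_0+\gamma_2)$, and
\[
T_e\le C\mf d_{\mathsf e_0}+C\,\mc S(\zeta_0)\,(|m(\zeta_0)|+\gamma_0)^k\gamma_2^2\,.
\]
If $\gamma_1=1$, the last term is at most $C\mf d_{\mathsf e_1}$.
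Otherwise $\mc S(\zeta_0)$ and $\mc S(\zeta_1)$ are comparable by (O2),
and $|m(\zeta_0)|\le|m(\zeta_1)|+\gamma_1+C/N$. Use \eqref{young} and
$\gamma_j^k\gamma_2^2\le\gamma_j^{k+2}+\gamma_2^{k+2}$. In both cases
\[
T_e\le C(\mf d_{\mathsf e_0}+\mf d_{\mathsf e_1}+\mf d_{\mathsf e_2}+\mf r_{\mathsf e_2})\,.
\]
Each edge occurs on the right for a bounded number of adjacent edges.
So for small $|a|$ and $\varepsilon$, the terms with $D_e$ and
$\mf d_e$ in these errors are absorbed by the dissipation of Step 1.

\smallskip\noindent\emph{Step 4: flips at the mark.}
If $\zeta$ is marked at $x\in\Gamma_N$, they contribute
$S(b_x-\theta)\Phi'_{\rho_x}(\theta)$. If $|m|\ge2|b_x-\rho_x|$, by
convexity this is at most
$-S\Phi_{\rho_x}(\theta)/2\le-c\,\mc Sm^{k+2}$. Otherwise it is
$O(SN^{-k-2})$, and so is $\mc Sm^{k+2}$. Adding all contributions
proves the lemma.
\end{proof}

\begin{lemma}\label{l42}
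For every strictly positive $\mu$, $\ \mc B\le C(\mc D+M_k+N^{2-k})$.
\end{lemma}

\begin{proof}
Apply (O4) to $\Theta=\mc S^{1/2}\min\{|m|,t_0\}^{k/2+1}$. It suffices
to show that $(\nabla_e\Theta)^2\le C(\mf d_e+\mf r_e)$ on moving
edges. This is clear if $\gamma_e=1$. If $\gamma_e<1$, then
$\mc S'/\mc S=e^{O(\gamma_e)}$ by (O2). The factor $\min\{|m|,t_0\}$
changes by at most $\gamma_e+C/N$, and it changes only if $|m|$ or
$|m'|$ is below $t_0$, in which case $\mc S\le CS$. The claim follows
from \eqref{young}.
\end{proof}

For the rest of this section let $\epsilon=2\kappa$, so that
$10(d+1)\epsilon=1/36$.

\begin{lemma}\label{l43}
Fix $C_0$. Uniformly over admissible $\mu$ with $\mc B(\mu)\le C_0$,
\[
M_k\le CN^{-3\epsilon}\,\mc D+CN^{6d-\epsilon k}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: good configurations.}
Call $\eta$ \emph{tame} if $\chi(\theta_x(\eta))\ge N^{-\epsilon}$ for
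all $x$. In this case $\mu(\eta^x)\ge N^{-\epsilon}\mu(\eta)$ for all
$x$. Since $\sum_\zeta\mc S\le CN^d(1+\mc B)$, the configurations which
are not tame have total mass $p_N\le CN^{d-\epsilon k}$.

Call $\eta$ \emph{good} if all configurations within Hamming distance
$3$ of it are tame, and no $\lceil N^{2\epsilon}\rceil$ consecutive
sites of a lattice line carry the same value. Comparing $\eta$ with a
nearest configuration which is not tame, we see that the first
condition fails with probability at most $CN^{3d+3\epsilon}p_N$. Let
$A_j$ be the event that the first $j$ sites of a given segment carry a
given value. Conditioning on all sites but the $j$-th one,
$\mu(A_j)\le(1-N^{-\epsilon})\mu(A_{j-1})+p_N$. A given long run
therefore has probability at most $e^{-N^\epsilon}+N^\epsilon p_N$.
Altogether,
\[
\mu\{\eta\text{ is not good}\}\le CN^{5d-\epsilon k}.
\]

\smallskip\noindent\emph{Step 2: averaging.}
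Partition $\Omega_N$ into rectangles $\Lambda$ with sides between $L$
and $2L$, where $L=\lfloor N^{1-10\epsilon}\rfloor$. Let $\bar\eta_x$
be the average of $\eta$ over the rectangle containing $x$. By Lemma
\ref{l33}, $\max_x|\bar\eta_x-\rho_x|\le CN^{-10\epsilon}$ outside an
event of probability $Ce^{-c\sqrt N}$. Since $m_x$ is the conditional
expectation of $\omega_x$ given the other sites,
\begin{align*}
N^dM_{k+2}&=\sum_xE^\mu[\omega_xm_x^{k+1}]\\
&=\sum_xE^\mu[(\bar\eta_x-\rho_x)m_x^{k+1}]
+\sum_\Lambda\frac1{|\Lambda|}\sum_{x,y\in\Lambda}
E^\mu\big[\eta_x(1-\eta_y)(m_x^{k+1}-m_y^{k+1})\big].
\end{align*}
Let $\vartheta=m|m|^{k/2}$. We have
$|m_x^{k+1}-m_y^{k+1}|\le C|\vartheta_x-\vartheta_y|(|m_x|^{k/2}+|m_y|^{k/2})$.
By Schwarz inequality,
\begin{equation}\label{Mk2}
M_{k+2}\le CN^{-10\epsilon}M_k+C\sqrt{\Xi M_k}+CN^{5d-\epsilon k},
\end{equation}
where
\[
\Xi=N^{-d}\sum_\Lambda\frac1{|\Lambda|}\sum_{x,y\in\Lambda}\
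\sum_{\eta\text{ good}}\mu(\eta)\,\eta_x(1-\eta_y)\,
\{\vartheta_x(\eta)-\vartheta_y(\eta)\}^2 .
\]

\smallskip\noindent\emph{Step 3: paths.}
Fix $x,y\in\Lambda$ and a good $\eta$ with $\eta_x=1$, $\eta_y=0$.
Display only the symbols at $(x,y)$. We join $(*,0)$ to $(1,*)$
through $(0,*)$.

For the first leg, take the lattice path from $x$ to $y$ in $\Lambda$
which adjusts one coordinate after the other. Transpose the mark with
the successive vacant sites of this path. Each transposition is made
by sliding the mark forward across a run of particles and then sliding
the hole back. This leg has at most $CL$ edges.

For the second leg, take a segment from $x$ to $\Gamma_N$, parallel to
$e_1$, which avoids $y$. Let $y_0=x,y_1,\dots,y_n$ be the sites of the
segment occupied in $\eta$. Bring the particle at $y_1$ to $y_0$, then
the one at $y_2$ to $y_1$, and so on. Finally create a particle at the
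end of the segment and bring it to $y_n$. This leg has at most $CN$
edges.

Every $\zeta$ on these paths agrees with $\eta$ outside the mark and
at most three other sites. Hence $\mu(\eta)\le N^{3\epsilon}S(\zeta)$.
Each of the three sites is $x$, or lies on the lattice path or segment
within distance $CN^{2\epsilon}$ of the current move. Hence, given
$x$, $y$ and an edge, at most $CN^{6\epsilon}$ good configurations use
this edge.

An edge belongs to the first leg for at most $CL^{d+1}$ pairs $(x,y)$.
It belongs to the second leg for at most $CL$ pairs, because $y$ is
then the mark and $x$ lies on the line of the move. Schwarz inequality
along the paths gives
\[
\Xi\le CN^{9\epsilon}\,(L^2+NL^{1-d})\,N^{-d}\sum_e(S+S')(\nabla_e\vartheta)^2 .
\]
The summand is at most $C\mf d_e$, or $C(\mf d_e+\mf r_e)$ for a
moving edge, by \eqref{young}. Thus
$\Xi\le CN^{-10\epsilon}(\mc D+M_k+N^{2-k})$, and by \eqref{Mk2},
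\[
M_{k+2}\le CN^{-5\epsilon}(\mc D+M_k)+CN^{5d-\epsilon k}.
\]
The lemma follows, since $m^k\le N^{2\epsilon}m^{k+2}+N^{-\epsilon k}$.
\end{proof}

Theorem \ref{t2} is a particular case of the next result.

\begin{proposition}\label{p44}
For every $K'$ there is $a_0(K',d,b)>0$ such that, for $|a|\le a_0$ and
uniformly over admissible $\mu$,
\[
\mu\{\max_x|m_x|>N^{-\kappa}\}\le CN^{-K'}.
\]
\end{proposition}

\begin{proof}
Let $\mu_t=\mf h_jP_t$. By Lemmas \ref{l41} and \ref{l42},
\[
\frac d{dt}\mc B\le-c\,\mc B-c\,\mc D+CM_k+CN^{2-k}.
\]
Since $M_k\le2$, the stationary case gives $\mc B(\mss)\le C$. Under
$\mf h_j$, the conditional density at $x$ is either $\rho_x$ or a
conditional expectation of the one under $\mss$. By Jensen's
inequality, $\mc B(\mf h_j)\le\mc B(\mss)$. Therefore
$\mc B(\mu_t)\le C$ for all $j$ and $t$.

Lemma \ref{l43} now applies, and gives
$d\mc B/dt\le-c\,\mc B+CN^{6d-\epsilon k}$. Hence
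$\mc B\le CN^{6d-\epsilon k}$, first for $\mss$ and then for all
admissible measures. By Chebyshev's inequality, the probability to be
bounded is at most $CN^{d+\kappa(k+2)}\mc B\le CN^{8d-\kappa k}$. It
remains to choose $k\ge(K'+8d)/\kappa$.
\end{proof}

\section{The Poincar\'e inequality}\label{s5}

We now estimate the derivative at the mark of a solution of the
backward equation, and deduce Theorem \ref{t3}. Fix $K'$, assume the
conclusion of Proposition \ref{p44}, and let $\mu$ be admissible.

Given three sites, a \emph{cell} is a set of eight configurations
which agree outside these sites. The cell is \emph{regular} if
$\max_x|m_x|\le N^{-\kappa}$ for all its members. Flipping one site of
a configuration with this property changes its mass by a bounded
factor. This has two consequences. The members of a regular cell have
mass comparable to the mass $\bar\mu$ of the cell. Also, for any three
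sites, the cells which are not regular have total mass at most
$CN^{-K'}$.

For $v:X_N\to\bb R$, define on marked configurations
\begin{gather*}
v^i=v(\zeta^i),\qquad\partial v=v^1-v^0,\qquad\bar v=\theta v^1+(1-\theta)v^0,\\
\tilde v^i=v^i-\bar v=(i-\theta)\,\partial v,\qquad
J=S\chi(\theta)\,\partial v=\mu^1\tilde v^1=-\mu^0\tilde v^0 .
\end{gather*}
Let $\tilde\Upsilon$ be defined from $\tilde\cl$ as $\Upsilon$ is from
$\cl$, and set
\begin{gather*}
\mc G(v,B)=\sum_\zeta J\,\partial B\,,\qquad
\mc G(v)=\mc G(v,v)=\sum_{\zeta,i}\mu^i(\tilde v^i)^2,\\
\mc E(v)=N^2\sum_{\zeta,i}\mu^i\,\tilde\Upsilon(\tilde v)(\zeta,i)\,,\qquad
\mc R(v)=N^{d+2-K'}\|v\|_\infty^2\,.
\end{gather*}
Clearly,
\begin{equation}\label{Gcomp}
\mc G(v)\le\sum_xE^\mu[(\partial_xv)^2]\le C\mc G(v)+C\mc R(v)\,.
\end{equation}
For an edge $e$, let $\Delta_e=\max_i|\nabla_e\tilde v^i|$. Since
$\partial v=\tilde v^1-\tilde v^0$ and $\tilde v^0=-\theta\,\partial v$,
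\begin{equation}\label{edge}
|\nabla_e\partial v|+|\partial v(\zeta)|\,|\nabla_e\theta|\le C\Delta_e
\qquad\text{for }\zeta\in e\,.
\end{equation}
If the configurations underlying $e$ lie in a regular cell, then $e$
contributes at least $cN^2\bar\mu\Delta_e^2$ to $\mc E(v)$.

\begin{lemma}\label{l51}
Each of the following quantities is at most $C\{\mc E(v)+\mc R(v)\}$:
\begin{gather*}
N^2\sum_{e\text{ adjacent}}|\nabla_eJ\,\nabla_e\bar v|\,,\qquad
N^2E^\mu[\Upsilon(v)]\,,\qquad\mc G(v)\,,\\
N^2\sum_{x:\,|x_1|\ge N-2}E^\mu[(\partial_xv)^2]\,.
\end{gather*}
\end{lemma}

\begin{proof}
All edges used below lie in cells over three consecutive sites of a
line. The cells which are not regular contribute at most $C\mc R(v)$,
so we consider only regular ones.

Let $\mathsf e_0$ be adjacent, let $\mathsf e_1$, $\mathsf e_2$ be as
in (O3), and let $\bar\Delta=\max_j\Delta_{\mathsf e_j}$. By (O3),
\[
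|\nabla_{\mathsf e_0}v^p|=|\nabla_{\mathsf e_2}\partial v|\,,\qquad
|\nabla_{\mathsf e_0}\mu^p|\le C\bar\mu\,|\nabla_{\mathsf e_2}\theta|\,.
\]
Since $\bar v=v^p-\tilde v^p$, we get
$|\nabla_{\mathsf e_0}\bar v|\le C\bar\Delta$. The three edges form a
path, so by \eqref{edge},
$|\partial v|\,|\nabla_{\mathsf e_2}\theta|\le C\bar\Delta$ at each of
its vertices. Since $J=\pm\mu^p\tilde v^p$, we get
$|\nabla_{\mathsf e_0}J|\le C\bar\mu\bar\Delta$. This proves the first
bound.

The increment of $v$ under an exchange of different values is
$\pm\nabla_e\partial v$ for a moving edge $e$ on the same bond. The
flips at the mark contribute at least
$cN^2\sum_{x\in\Gamma_N}E^\mu[(\partial_xv)^2]$ to $\mc E(v)$. These
two facts give the second bound.

Let $\Theta=\{S\chi(\theta)\}^{1/2}\partial v$. By (O2) and
\eqref{edge}, $(\nabla_e\Theta)^2\le C\bar\mu\Delta_e^2$ on moving
edges, and (O4) gives the third bound. The fourth follows by sliding
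the mark at most one step, to $\Gamma_N$.
\end{proof}

\begin{lemma}\label{l52}
Let $\mu_t=\mf h_jP_t$, and let $\partial_tv_t+N^2\cl v_t=-B_t$.
Compute $\mc G$ and $\mc E$ at time $t$ with the measure $\mu_t$. If
$|a|$ is small enough,
\[
\frac d{dt}\mc G(v_t)\ge\frac12\,\mc E(v_t)-2\,\mc G(v_t,B_t)-C\mc R(v_t)\,.
\]
\end{lemma}

\begin{proof}
Differentiate $\sum\mu^i(v^i-\bar v)^2$. The derivative of $\bar v$
does not contribute, because $\sum_i\mu^i\tilde v^i=0$. We have
$\cl v=\tilde\cl\tilde v+\tilde\cl\bar v$, so by \eqref{lift},
\[
\frac d{dt}\mc G(v)=\mc E(v)-2\,\mc G(v,B)
-2N^2\sum_\zeta J\,\{\tilde\cl\bar v(\zeta,1)-\tilde\cl\bar v(\zeta,0)\}\,.
\]
By (O1), the last term equals
$2aN^2\sum_{e\text{ adjacent}}\nabla_eJ\,\nabla_e\bar v$. Apply Lemma
\ref{l51}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $K'=K+3d+2$, $T=N$ and $v_t=P_{T-t}f$. Then
$\mc R(v_t)\le\mc R(f)$. Lemmas \ref{l51} and \ref{l52}, with
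$\mu_t=\mss$ and $B=0$, give
\[
\Var_{\mss}(f)-\Var_{\mss}(P_Tf)=N^2\int_0^TE^{\mss}[\Upsilon(v_t)]\,dt
\le C\mc G(f)+CT\,\mc R(f)\,.
\]
With $\mu_t=\mf h_jP_t$, the same lemmas give
$d\mc G/dt\ge c\,\mc G-C\mc R(f)$. At time $T$ we have
$\mc G\le CN^d\|f\|^2_\infty$. By Gronwall's lemma and \eqref{Gcomp},
\[
E^{\mf h_j}\big[(\partial_xP_Tf)^2\big]\le C\mc R(f)\qquad\text{for all }j,\ x.
\]
Let $\eta$, $\eta'$ be independent, with laws $\mss$, $\nu$. Passing
from $\eta'$ to $\eta$ one site at a time,
\begin{align*}
\Var_{\mss}(P_Tf)&\le E\big[\{P_Tf(\eta)-P_Tf(\eta')\}^2\big]\\
&\le|\Omega_N|\sum_jE^{\mf h_j}\big[(\partial_{z_j}P_Tf)^2\big]\le CN^{2d}\,\mc R(f)\,.
\end{align*}
Together with \eqref{Gcomp}, this proves the theorem.
\end{proof}

\section{Stationary fluctuations}

Theorem \ref{t4} follows from the martingale central limit theorem
once the drift of the field is known to be linear. This is the content
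of the Boltzmann--Gibbs principle below. Its proof involves only the
derivative of the nonlinear part of the drift. The mean of that part,
which may diverge, plays no role.

In this section $\mu=\mss$ and $K'=4d+3$, and $|a|$ is so small that
the results of Section \ref{s5} hold. In particular, Theorem \ref{t3}
holds with $K=d+1$.

\begin{proposition}[Boltzmann--Gibbs principle]\label{p61}
Let $G\in C^\infty(\overline\Omega)$ vanish on $\Gamma$, and let
$B=N^{d/2}\{N^2\cl Z(G)-Z(\mc AG)\}$. For $T>0$ and $w\in C([0,T])$,
the stationary process satisfies
\[
\lim_{N\to\infty}\Var\Big(\int_0^Tw(t)\,B(\eta(t))\,dt\Big)=0\,.
\]
\end{proposition}

\begin{proof}
We claim that there is a sequence $\varepsilon_N\to0$ such that, for
all $v$,
\begin{equation}\label{kv}
|\mc G(v,B)|\le\varepsilon_N\,\mc N(v)\,,\qquad
\mc N(v):=\{\mc E(v)+\mc R(v)\}^{1/2}.
\end{equation}
By \eqref{lin}, $\partial_yB=O(N^{1-d/2})$ if $|y_1|\ge N-2$. For the
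other sites, $N^{d/2}\partial_yB$ equals
\[
a\sum_i\partial^2_{u_i}G(y/N)\,
\{2\omega_{y+e_i}+2\omega_{y-e_i}-\omega_{y+2e_i}-\omega_{y-2e_i}\}+O(1/N)\,.
\]
By Schwarz inequality and Lemma \ref{l51}, the sites with
$|y_1|\ge N-2$ contribute at most $CN^{-1/2}\mc N(v)$ to $\mc G(v,B)$,
and the terms $O(1/N)$ at most $CN^{-1}\mc N(v)$. It remains to bound
\[
N^{-d/2}\sum_y\Big|\sum_{\zeta\text{ marked at }y}J(\zeta)\,\omega_{y+s}\Big|
\]
for a fixed $s\in\{\pm e_i,\pm2e_i\}$.

Fix $n\ge1$ and let $y_l=y+s\pm le_2$, $0\le l\le n$, with the sign
chosen so that these sites avoid $y$. Let
$\bar\omega=n^{-1}\sum_{l=1}^n\omega_{y_l}$. For $z\ne z'$, Proposition
\ref{p44} gives
$|E^\mu[\omega_z\omega_{z'}]|=|E^\mu[m_z\omega_{z'}]|\le CN^{-\kappa}$.
So with $\bar\omega$ in place of $\omega_{y+s}$, the expression is at
most $C(n^{-1}+N^{-\kappa})^{1/2}\mc N(v)$.

Up to $O(n/N)$, the difference $\omega_{y+s}-\bar\omega$ is a
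combination, with coefficients in $[0,1]$, of the $n$ variables
$\eta_{y_l}-\eta_{y_{l+1}}$. Each of them is odd under the exchange
over $\{y_l,y_{l+1}\}$. Its sum against $J$ is therefore at most
$\sum_e|\nabla_eJ|$, over the edges on this bond with mark $y$. In a
regular cell over $\{y,y_l,y_{l+1}\}$, the exchange multiplies $\mu^0$
and $\mu^1$ by $1+O(N^{-\kappa})$. Hence, by \eqref{edge},
\[
|\nabla_eJ|\le C\bar\mu\,(\Delta_e+N^{-\kappa}|\partial v|)\,.
\]
After summation over $y$, the other cells contribute at most
$CN^{d/2-K'}\|v\|_\infty\le CN^{-1}\mc N(v)$. By Schwarz inequality,
the difference contributes at most $CnN^{-\kappa}\mc N(v)$ in all.
Letting $N\to\infty$ and then $n\to\infty$ proves \eqref{kv}.

Let $v_t=\int_t^Tw(s)P_{s-t}B\,ds$. This function solves the equation
of Lemma \ref{l52} with $B_t=w(t)B$, and $v_T=0$. Moreover
$\|v_t\|_\infty\le CN^{d/2}$, so that $\mc R(v_t)\to0$ uniformly in
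$t$. Integrate the inequality of Lemma \ref{l52}, and use \eqref{kv}
and Young's inequality. We obtain
\[
\mc G(v_0)+\int_0^T\mc E(v_t)\,dt\;\longrightarrow\;0\,.
\]
The process $v_t(\eta(t))+\int_0^tw(s)B(\eta(s))\,ds$ is a martingale.
Hence the variance in the statement equals
\[
\Var_{\mss}(v_0)+N^2\int_0^TE^{\mss}[\Upsilon(v_t)]\,dt\,,
\]
which tends to $0$ by Theorem \ref{t3}, \eqref{Gcomp} and Lemma
\ref{l51}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
By Theorem \ref{t3}, for every continuous $G$,
\begin{equation}\label{var}
\limsup_{N\to\infty}E^{\mss}[Y^N(G)^2]\le C\|G\|^2_{L^2(\Omega)}\,.
\end{equation}
By \eqref{cov}, $\mc C$ is a bounded quadratic form on $L^2(\Omega)$.
We may therefore assume that $G$ is a finite combination of the
eigenfunctions $U_n$.

Fix $T>0$, and let $G_t=e^{(T-t)\mc A}G$. Let $Y_t^N$ be the field of
the stationary process at time $t$. By Dynkin's formula and
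Proposition \ref{p61}, applied to each eigenfunction,
\[
Y_T^N(G)=Y_0^N(e^{T\mc A}G)+\mc M_T^N+o(1)\qquad\text{in }L^2.
\]
Here $\mc M^N$ is a martingale with jumps $O(N^{-d/2-1})$. Its
predictable variation has density
\[
N^{-d}\sum_{i,x}r_{x,x+e_i}\,(\eta_x-\eta_{x+e_i})^2\,
[\partial_{u_i}G_t(x/N)]^2+O(1/N)\,,
\]
evaluated at $\eta(t)$.

By Theorem \ref{t2}, $|E^{\mss}[\omega_A]|\le CN^{-\kappa}$ for all
$A\ne\varnothing$. So the mean of this density converges to
$\int\sigma(\bar\rho)\|\nabla G_t\|^2du$. Its variance tends to $0$ by
Theorem \ref{t3}. A martingale whose jumps tend to $0$ uniformly, and
whose predictable variation has a continuous deterministic limit, is
asymptotically Gaussian \cite[Theorem 7.1.4]{EK}. Thus $\mc M^N_T$
converges in law to a centered Gaussian variable with variance
\[
\int_0^Tdt\int_\Omega\sigma(\bar\rho)\,\|\nabla e^{t\mc A}G\|^2\,du\,,
\]
and its variance has the same limit. By \eqref{var}, the limit
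superior of the variance of $Y_0^N(e^{T\mc A}G)$ is at most
$Ce^{-2\alpha_1T}$. The law of $Y_T^N(G)$ does not depend on $T$, and
the theorem follows by letting $T\to\infty$.
\end{proof}

\end{document}
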